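# Approximating the Stackelberg Pricing Problem for Shortest Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the approximability of the basic toll setting problem, in which a leader prices some arcs of a directed network and a single follower buys a shortest path. An $O(\log n)$-approximation for $n$ tollable arcs has been known since 2005, while the best lower bound known to us is $2-o(1)$. We show that every constant factor is $\mathsf{NP}$-hard and that a factor of $(\log n)^{1-\varepsilon}$ requires quasi-polynomial algorithms for $\mathsf{NP}$. Under the Gap Exponential Time Hypothesis, the logarithmic guarantee is optimal up to a constant factor. Our reduction uses arc costs that also arise in the design of potential-based flow networks, where a single Lagrange multiplier governs optimal paths of all lengths.

**Keywords:** network pricing, Stackelberg games, hardness of approximation, potential-based flows

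## 1 Introduction

Network pricing models describe an operator who owns part of a network and competes with the rest of it. Formally, we are given a directed graph $G=(V,A)$ with costs $c\in\mathbb Q_{\ge0}^A$, two nodes $s,t\in V$, and a set $T\subseteq A$ of $n$ *tollable* arcs. The other arcs are called *fixed*, and we assume that they contain an $s$–$t$ path. A *leader* announces a non-negative toll for each tollable arc. A *follower* then travels along an $s$–$t$ path that is shortest with respect to costs plus tolls, and the leader collects the tolls on this path.

The model was introduced by Labbé, Marcotte, and Savard [19] for highway pricing and is a standard example of bilevel optimization. Its difficulty lies in the fixed arcs. They limit the tolls by offering detours to the follower, but the leader may also route the follower through them in order to charge more elsewhere.

With $\mathcal P$ denoting the set of $s$–$t$ paths, the *Stackelberg Shortest Path Problem* reads

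$$
\begin{aligned}
\max_{\tau,P}\quad & \sum_{a\in P}\tau_a\\
\text{s.t.}\quad & P\in\operatorname*{argmin}_{Q\in\mathcal P}\ \sum_{a\in Q}(c_a+\tau_a),\\
& \tau\in\mathbb R^A_{\ge0},\qquad \tau_a=0\ \text{ for all } a\in A\setminus T .
\end{aligned}
\tag{1}
$$

We write $\mathrm{OPT}$ for its optimal value. An $\alpha$-approximation computes, in polynomial time, tolls with revenue at least $\mathrm{OPT}/\alpha$. Formulation (1) breaks ties in favor of the leader, but none of our proofs depends on this.

Roch, Savard, and Marcotte [21] gave a $(\frac12\log_2 n+1)$-approximation. Whether a constant factor is possible has, to our knowledge, remained open since then.

### 1.1 Our Results

We show that no constant factor is possible unless $\mathsf P=\mathsf{NP}$. Under stronger assumptions, we close the gap to the logarithmic upper bound; see Table 1. All results hold for one follower on an acyclic graph with polynomially bounded integer costs.

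| factor | status | assumption | reference |
|---|---|---|---|
| $\frac12\log_2 n+1$ | achievable | none | [21] |
| $2-\varepsilon$ | impossible | $\mathsf P\ne\mathsf{NP}$ | [6] |
| any constant | impossible | $\mathsf P\ne\mathsf{NP}$ | Thm. 7(a) |
| $(\log n)^{1-\varepsilon}$ | impossible | $\mathsf{NP}\not\subseteq\mathsf{QP}$ | Thm. 7(b) |
| $o(\log n/\log\log\log n)$ | impossible | randomized ETH | Thm. 7(c) |
| $o(\log n)$ | impossible | randomized Gap-ETH | Thm. 7(d) |

*Table 1: Approximability of Problem (1). Here $\mathsf{QP}$ denotes deterministic quasi-polynomial time.*

Our cost function also arises in a different problem. Klimm, Pfetsch, Skutella, and Strubberg [18] design potential-based flow networks of degree $r$ by expressing all conductances on a path through one Lagrange multiplier. The cost of the path then becomes the $\frac{r+1}{r}$-th power of its length. In their formulas, the multiplier equals a $1/r$ fraction of that cost, whatever the length.

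They use this structure to obtain shortest path algorithms, and we use the same power law to constrain the leader. We let a fixed arc that skips a distance $\ell$ cost as much as an optimally designed path of $\ell$ arcs, with $r$ logarithmic in the total distance. The multiplier then bounds the tolls that fit between consecutive skips. This leaves the leader about a $1/r$ fraction of the total cost, no matter which skip lengths are used or how they are mixed.

In Section 3, we turn this into a reduction from satisfiability. It is parameterized by a *schedule*, which distributes the clauses of a formula along a line, and it creates a gap of order $r$ divided by the *entropy* of the schedule. In Section 4, we construct a deterministic and a random schedule of small entropy. Section 5 derives the results of Table 1 and extends them to a follower who buys a perfect matching.

The exactly logarithmic bound needs Gap-ETH. We make no claims about undirected graphs or negative tolls.

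### 1.2 Related Work

Roch et al. [21] proved that Problem (1) is strongly $\mathsf{NP}$-hard. They also showed that the upper bound on $\mathrm{OPT}$ used by their algorithm can be off by a logarithmic factor. Joret [17] proved $\mathsf{APX}$-hardness. The closest work to ours is by Briest, Chalermsook, Khanna, Laekhanukit, and Nanongkai [6], who obtained hardness within $2-o(1)$.

We adopt the layout of these reductions: tollable arcs represent partial assignments, they are arranged in series, and fixed shortcuts join inconsistent assignments. Our contributions are the superlinear shortcut costs, the schedules, and the entropy analysis that connects the two.

Briest, Hoefer, and Krysta [7] showed that a logarithmic guarantee holds for a single follower with any combinatorial minimization problem. It suffices to put the same toll on all tollable items and to search for this toll on a geometric grid. A related result is due to Balcan, Blum, and Mansour [4]. Cardinal et al. [8] study followers who buy spanning trees. Nearly logarithmic lower bounds are known for pricing problems with many customers, see Chalermsook et al. [9], but these do not apply to a single follower. For recent exact formulations of network pricing under congestion, see Anjos and Neto [1].

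Representing a formula by partial assignments and their conflicts goes back to Feige et al. [14]. Amplifying the resulting gap with dispersers is due to Zuckerman [22], and Chalermsook et al. [10] used dispersers in combination with Gap-ETH. Our random schedule is such a disperser.

## 2 Preliminaries

We write $\log$ for the binary logarithm and $\ln$ for the natural one. The *entropy* of positive numbers $g_1,\dots,g_p$ with sum $L$ is

$$
H(g_1,\dots,g_p):=\sum_{j=1}^p\frac{g_j}{L}\ln\frac{L}{g_j}.
$$

It is at most $\ln p$ by concavity of the logarithm. Section 2.1 introduces the cost function of our reduction, and Section 2.2 the problem that we reduce from.

### 2.1 Paths in Potential-Based Flow Networks

Consider a path on which each arc $a$ receives a conductance $y_a>0$ at cost $\omega_ay_a$, subject to the resistance bound $\sum_a y_a^{-r}\le1$. Klimm et al. [18, Section 3.2] show that an optimal solution has a multiplier $\lambda$ with $\lambda=\omega_ay_a^{r+1}/r$ for all $a$, and that its cost is $\bigl(\sum_a\omega_a^{r/(r+1)}\bigr)^{(r+1)/r}$.

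Fix an integer $N\ge8$ and let $r:=\lfloor\log N\rfloor$. For a path of $\ell$ arcs with $\omega_a=N^{-1/r}$, the optimal cost and the multiplier are

$$
\varphi(\ell):=\ell\,\Bigl(\frac{\ell}{N}\Bigr)^{1/r}
\qquad\text{and}\qquad
\lambda(\ell):=\frac{\varphi(\ell)}{r}.
\tag{2}
$$

To see the connection with pricing, imagine a follower who covers a distance $N$ in hops of a freely chosen length $\ell$, paying $\varphi(\ell)$ plus a uniform toll per hop. The cost per unit distance is minimal when the toll equals $\lambda(\ell)$. Thus, at every scale $\ell\le N$, a uniform toll earns at most $(N/\ell)\lambda(\ell)\le N/r$. The following lemma is the form of this observation that we need for hops of unequal lengths.

**Lemma 1.** *The function $\varphi$ has the following properties.*

*(a) For positive integers $g_1,\dots,g_p$ with sum $L\le N$,*

$$
0\le\varphi(L)-\sum_{j=1}^p\varphi(g_j)\le\lambda(L)\,H(g_1,\dots,g_p)\le\frac Lr\,H(g_1,\dots,g_p).
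$$

*(b) We have $\varphi(1)\le\frac12$, and $0\le\ell-\varphi(\ell)\le\frac{N}{er}$ for $1\le\ell\le N$.*

*Proof.* For $x\in(0,1]$, we have

$$
1-\frac1r\ln\frac1x\le x^{1/r}\le1.
\tag{3}
$$

By definition, $\varphi(g_j)=\varphi(L)\cdot(g_j/L)\cdot(g_j/L)^{1/r}$. Applying (3) with $x=g_j/L$ and summing over $j$ gives the first two inequalities in (a). The third follows from $\varphi(L)\le L$.

For (b), note that $r\le\log N$ implies $\varphi(1)=N^{-1/r}\le\frac12$. Moreover, (3) with $x=\ell/N$ yields

$$
0\le\ell-\varphi(\ell)\le\frac Nr\,x\ln\frac1x\le\frac N{er}.\qquad\square
$$

To obtain rational costs, we use $\bar\varphi(\ell):=\lceil N\varphi(\ell)\rceil/N$, which lies between $\varphi(\ell)$ and $\varphi(\ell)+1/N$. Since $N\varphi(\ell)$ is the $r$-th root of the integer $N^{r-1}\ell^{r+1}$, this value can be computed exactly in polynomial time.

### 2.2 Formulas and Schedules

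Let $F$ be a 3-CNF formula with $m\ge2$ clauses, numbered $0,\dots,m-1$. We denote by $\operatorname{val}(F)$ the largest fraction of clauses satisfied by one assignment.

We use the PCP theorem [2, 3] in the form proved by Dinur [11], building on Ben-Sasson and Sudan [5]. It provides a constant $\delta\in(0,\frac12)$ and a polynomial-time map from 3-CNF formulas with $\nu$ clauses to 3-CNF formulas $F$ with $m\le\nu(\log\nu)^{O(1)}$ clauses. Satisfiable formulas are mapped to satisfiable ones, and all others to formulas with $\operatorname{val}(F)<1-2\delta$.

We also use the randomized versions of two standard hypotheses.

- **ETH** [15, 16]: No randomized algorithm decides satisfiability of 3-CNF formulas with $\nu$ clauses in time $2^{o(\nu)}$.
- **Gap-ETH** [12, 20]: There are constants $\beta>0$ and $\delta\in(0,\frac12)$ such that no randomized algorithm distinguishes $\operatorname{val}(F)=1$ from $\operatorname{val}(F)<1-2\delta$ in time $O(2^{\beta m})$.

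In both cases, the algorithm must be correct with probability at least $2/3$. From now on, $\delta\in(0,\frac12)$ is a fixed constant.

A *schedule* of length $N$ and width $D$ assigns to each *station* $i\in\{1,\dots,N-1\}$ a set $X_i$ of at most $D$ clauses. A set $S$ of stations is *rich* if $\bigl|\bigcup_{i\in S}X_i\bigr|\ge(1-\delta)m$, and *poor* otherwise.

For integers $0\le x<x'\le N$, a set $S$ of stations strictly between $x$ and $x'$ cuts the interval $[x,x']$ into $|S|+1$ subintervals, which we call *gaps*. We say that the schedule has *entropy at most $\kappa$* if, for all such $x,x'$ and every poor such $S$, the gap lengths have entropy at most $\kappa$.

A *label* of station $i$ is an assignment to the variables occurring in $X_i$ that satisfies all clauses of $X_i$. A station has at most $8^D$ labels. Two labels *conflict* if they assign different values to some variable.

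**Lemma 2.** *Suppose that $\operatorname{val}(F)<1-2\delta$. Let $S$ and $S'$ be disjoint rich sets, and choose one label for each station in $S\cup S'$. Then some label chosen in $S$ conflicts with some label chosen in $S'$.*

*Proof.* Assume that there is no such conflict. Let $Y$ be the set of clauses that occur both at a station of $S$ and at a station of $S'$. Then $|Y|\ge(1-2\delta)m$.

Every variable of a clause in $Y$ receives a value from at least one label in $S$ and from at least one label in $S'$. Each value that it receives from $S$ equals each value that it receives from $S'$, so all of these values coincide. The common values satisfy every clause of $Y$, because they agree with a label that satisfies this clause. This contradicts $\operatorname{val}(F)<1-2\delta$. $\square$

## 3 Pricing Networks from Schedules

This section contains the reduction. If some station has no label, then $F$ is unsatisfiable and no reduction is needed. We therefore assume that every station has a label.

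**Theorem 3.** *Given $F$ and a schedule of length $N\ge8$ and width $D$, one can construct in time polynomial in $m$, $N$, and $8^D$ an acyclic instance of Problem (1) with $N-1\le n\le N8^D$ and the following properties.*

*(a) If $F$ is satisfiable, then $\mathrm{OPT}\ge N/5$.*

*(b) If $\operatorname{val}(F)<1-2\delta$ and the schedule has entropy at most $\kappa$, then $\mathrm{OPT}\le(3\kappa+6)N/r$.*

We describe the network in Section 3.1 and prove the two claims in Sections 3.2 and 3.3.

### 3.1 Construction of the Network

Every node has a *position*. The source $s$ has position $0$ and the sink $t$ has position $N$. For each station $i$ and each of its labels $\sigma$, there are two nodes $u_{i,\sigma}$ and $w_{i,\sigma}$ at position $i$, joined by a tollable arc $(u_{i,\sigma},w_{i,\sigma})$ of cost $0$. There are two kinds of fixed arcs.

- **Inner arcs.** For stations $i<j$ with labels $\sigma$ and $\sigma'$, respectively, there is an arc $(w_{i,\sigma},u_{j,\sigma'})$ of cost $\bar\varphi(j-i)$ whenever $j=i+1$ or the two labels conflict.
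- **Outer arcs.** There is an arc $(s,t)$ of cost $N$. For every station $i$ and label $\sigma$, there are an arc $(s,u_{i,\sigma})$ of cost $i$ and an arc $(w_{i,\sigma},t)$ of cost $N-i$.

The graph is acyclic, and the bounds on $n$ and on the construction time are immediate. Multiplying all costs by $N$ turns them into integers of size at most $N^2$ and does not affect approximation factors.

The tollable arc is the only arc leaving $u_{i,\sigma}$ and the only arc entering $w_{i,\sigma}$. Hence, every $s$–$t$ path alternates between fixed and tollable arcs. By Lemma 1(b), a fixed arc from position $i$ to position $j$ costs at least $\varphi(j-i)$.

### 3.2 Proof of Theorem 3 (a)

Take a satisfying assignment, and let $\sigma_i$ be its restriction to the variables of station $i$. Put a toll of $\frac14$ on the arc of $\sigma_i$ for each $i$, and a toll of $N+1$ on all other tollable arcs. Because of the arc $(s,t)$, a shortest path uses none of the latter.

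The labels $\sigma_i$ do not conflict with each other. Thus, every remaining path other than $(s,t)$ enters at some station $i$, visits the stations $i,i+1,\dots,j$, and then goes to $t$. Its length is

$$
i+\frac{j-i+1}{4}+(j-i)\,\bar\varphi(1)+(N-j)
=N+\frac14-(j-i)\Bigl(\frac34-\bar\varphi(1)\Bigr).
$$

We have $\bar\varphi(1)\le\frac12+\frac1N\le\frac58$. The length is therefore minimized only by $i=1$ and $j=N-1$, and for this choice it is at most $N+\frac14-\frac{N-2}{8}<N$. The unique shortest path thus visits all stations, and the revenue is $(N-1)/4\ge N/5$. $\square$

### 3.3 Proof of Theorem 3 (b)

Fix arbitrary non-negative tolls and an arbitrary shortest path $P$. Let $i_1<\dots<i_k$ be the stations visited by $P$, and set $i_0:=0$ and $i_{k+1}:=N$. For $p\in\{1,\dots,k\}$, let $\sigma_p$ be the label that $P$ uses at station $i_p$, and let $\tau_p$ be the toll on its arc. For indices $0\le a<b\le k+1$, define

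$$
R(a,b):=\sum_{a<p<b}\tau_p
\qquad\text{and}\qquad
\Delta(a,b):=\varphi(i_b-i_a)-\sum_{p=a}^{b-1}\varphi(i_{p+1}-i_p).
$$

The revenue is $R(0,k+1)$. We first bound the tolls between two indices that are joined by a fixed arc.

**Lemma 4.** *Let $0\le a<b\le k+1$.*

*(a) If $0\le a'\le a$ and $b\le b'\le k+1$, then $\Delta(a,b)\le\Delta(a',b')$.*

*(b) If $1\le a<b\le k$ and $\sigma_a$ conflicts with $\sigma_b$, then $R(a,b)\le\Delta(a,b)+\frac1N$.*

*(c) If $a=0$ or $b=k+1$, then $R(a,b)\le\Delta(a,b)+\frac{N}{er}$.*

*Proof.* Split $i_{b'}-i_{a'}$ into the part $i_b-i_a$ and the parts $i_{p+1}-i_p$ with $a'\le p<a$ or $b\le p<b'$. The first inequality of Lemma 1(a), applied to this splitting, is claim (a).

For the other claims, consider the subpath of $P$ from its last node at position $i_a$ to its first node at position $i_b$. Its length is at least

$$
R(a,b)+\sum_{p=a}^{b-1}\varphi(i_{p+1}-i_p).
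$$

Since $P$ is shortest, this is at most the cost of any fixed arc with the same end nodes. In case (b), there is such an inner arc of cost at most $\varphi(i_b-i_a)+1/N$. In case (c), there is such an outer arc of cost $i_b-i_a$, which is at most $\varphi(i_b-i_a)+N/(er)$ by Lemma 1(b). $\square$

We now divide the visited stations into rich groups. Set $b_0:=0$. Given $b_{l-1}$, let $b_l\le k$ be the smallest index for which

$$
S_l:=\{i_p: b_{l-1}<p\le b_l\}
$$

is rich. We stop when no such index exists. Let $q\ge0$ be the number of groups obtained, and set $b_{q+1}:=k+1$.

For $l\in\{1,\dots,q+1\}$, we call the interval $[i_{b_{l-1}},i_{b_l}]$ the $l$-th *piece*. The pieces cover $[0,N]$ and have disjoint interiors. The visited stations in the interior of a piece form a poor set. For $l\le q$ this follows from the minimality of $b_l$, and for $l=q+1$ from the stopping rule. Lemma 1(a) and the entropy bound of the schedule therefore give

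$$
\Delta(b_{l-1},b_l)\le\frac{\kappa}{r}\,\bigl(i_{b_l}-i_{b_{l-1}}\bigr).
\tag{4}
$$

A *window* is a union of at most three consecutive pieces. Consider a window $[i_a,i_b]$ of length $L$ whose pieces have lengths $L_j$. Then $\Delta(a,b)$ is the sum of $\varphi(L)-\sum_j\varphi(L_j)$ and the $\Delta$-values of its pieces. The first term is at most $(L/r)\ln3$ by Lemma 1(a). Together with (4), we obtain

$$
\Delta(a,b)\le\frac{\kappa+\ln3}{r}\,(i_b-i_a)\qquad\text{for every window }[i_a,i_b].
\tag{5}
$$

If $q\le1$, then $[0,N]$ is a window. In this case, Lemma 4(c) and (5) bound the revenue by $(\kappa+\ln3+1/e)N/r$, and we are done.

Now let $q\ge2$. We split the revenue as

$$
R(0,k+1)=R(0,b_1+1)+\sum_{l=2}^{q-1}R(b_{l-1},b_l+1)+R(b_{q-1},k+1).
\tag{6}
$$

By Lemma 4(c) and (a), the first and the last term satisfy

$$
R(0,b_1+1)\le\Delta(b_0,b_2)+\frac N{er},
\qquad
R(b_{q-1},k+1)\le\Delta(b_{q-1},b_{q+1})+\frac N{er}.
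$$

For $2\le l\le q-1$, the term $R(b_{l-1},b_l+1)$ is the toll collected in $S_l$. Both neighboring groups are rich. By Lemma 2, there are thus indices $a,b$ with $i_a\in S_{l-1}$ and $i_b\in S_{l+1}$ such that $\sigma_a$ conflicts with $\sigma_b$. All stations of $S_l$ lie strictly between $i_a$ and $i_b$. Using the non-negativity of the tolls and then Lemma 4(b) and (a), we get

$$
R(b_{l-1},b_l+1)\le R(a,b)\le\Delta(a,b)+\frac1N\le\Delta(b_{l-2},b_{l+1})+\frac1N .
$$

We have now charged the $q$ terms of (6) to $q$ windows, where the $l$-th window contains only pieces numbered $l-1$, $l$, or $l+1$. Each piece lies in at most three of these windows, so their total length is at most $3N$. Using (5) and $q/N<1\le N/r$, we conclude that

$$
R(0,k+1)\le\frac{3(\kappa+\ln3)N}{r}+\frac{2N}{er}+\frac qN
\le\Bigl(3\kappa+3\ln3+\frac2e+1\Bigr)\frac Nr
\le(3\kappa+6)\frac Nr.\qquad\square
$$

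## 4 Schedules of Small Entropy

The ratio between the two bounds of Theorem 3 is

$$
\frac{r}{15\kappa+30}.
\tag{7}
$$

We therefore need schedules whose entropy is small compared to $\log N$. To control the size of the network, their width should be $O(\log N)$.

### 4.1 A Deterministic Schedule

Let $h\ge3$ be an integer and $N:=m^h$. The *digit schedule* writes station $i$ in base $m$, using $h$ digits including leading zeros, and lets $X_i$ be the set of these digits. Its width is $h$.

A poor set in this schedule can be large. However, it omits a constant fraction of the values in every digit, so most of an interval is covered by long gaps.

**Lemma 5.** *The digit schedule has entropy at most $(10/\delta)\ln m$.*

*Proof.* Let $S$ be a poor set of stations strictly between $x$ and $x'$. We may assume that $S\ne\emptyset$, since the entropy is zero otherwise. Let $L:=x'-x$, and choose $k\in\{0,\dots,h\}$ with $m^k\le L<m^{k+1}$. As $S$ is poor, all digits of all stations in $S$ belong to one set of fewer than $(1-\delta)m$ values.

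For $0\le j\le k$, a *$j$-block* is an interval $[ym^j,(y+1)m^j)$ with $y\in\mathbb Z$. We call it *occupied* if it contains a station of $S$. The interval $[x,x']$ meets at most $L/m^k+2\le3L/m^k$ of the $k$-blocks. Within a $k$-block, a $j$-block is specified by $k-j$ digits. Hence, the number of occupied $j$-blocks is at most

$$
\frac{3L}{m^k}\bigl((1-\delta)m\bigr)^{k-j}=\frac{3L}{m^j}(1-\delta)^{k-j}.
$$

Every gap has an end point in $S$. A gap of length at most $m^j$ therefore lies in the union of an occupied $j$-block and its two neighbors. Consequently, the gaps of length at most $m^j$ have total length at most $9L(1-\delta)^{k-j}$.

Choose a gap at random with probability proportional to its length $g$, and let $Z:=\log_m(L/g)$. The entropy of the gap lengths equals $\mathbb E[Z]\ln m$. Since $g\ge1$, we have $Z<k+1$. For $y\in\{1,\dots,k\}$, the event $Z\ge y$ implies $g<m^{k+1-y}$, and so it has probability at most $9(1-\delta)^{y-1}$. Thus,

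$$
\mathbb E[Z]\le1+\sum_{y=1}^{k}\Pr[Z\ge y]\le1+\frac9\delta\le\frac{10}\delta.\qquad\square
$$

### 4.2 A Random Schedule

With randomness, we can ensure that all poor sets are small. Let $r\ge3$ be an integer, $N:=2^r$, and $D:=\lceil3r/\delta\rceil$. In the *random schedule*, each station draws $D$ clauses independently and uniformly at random.

**Lemma 6.** *With probability at least $1-2^{-r}$, the random schedule has entropy at most $\ln\lceil m/r\rceil$.*

*Proof.* Let $M:=\lceil m/r\rceil$, so that $m\le rM$. If there is a poor set of $M$ stations, then all $DM$ draws of these stations miss some set of more than $\delta m$ clauses. We take a union bound over the set of clauses and the set of stations. The probability of this event is at most

$$
2^mN^M(1-\delta)^{DM}\le2^{2rM}e^{-3rM}\le2^{-r}.
$$

Subsets of poor sets are poor. Hence, outside this event, every poor set has fewer than $M$ stations. It creates at most $M$ gaps, whose entropy is at most $\ln M$. $\square$

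## 5 Complexity Results

We now combine Theorem 3 with the two schedules.

**Theorem 7.** *The following holds for Problem (1), even on acyclic graphs with polynomially bounded integer costs.*

*(a) For every constant $\alpha\ge1$, there is no $\alpha$-approximation, unless $\mathsf P=\mathsf{NP}$.*

*(b) For every $\varepsilon\in(0,1)$, there is no $(\log n)^{1-\varepsilon}$-approximation, unless $\mathsf{NP}\subseteq\mathsf{QP}$.*

*(c) Under ETH, there is no $o(\log n/\log\log\log n)$-approximation.*

*(d) Under Gap-ETH, there is no $o(\log n)$-approximation.*

*Proof.* The revenue of given tolls can be evaluated in polynomial time by finding a shortest path of least toll-free cost. An approximation whose factor is smaller than (7) therefore distinguishes the two cases of Theorem 3. In parts (a) to (c), we first apply the PCP theorem to obtain $F$. Formulas of bounded size are decided by enumeration.

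For (a) and (b), we use the digit schedule. Here $n\le(8m)^h$ and $r\ge h\log m-1\ge\frac h2\log m$. Lemma 5 gives $15\kappa+30\le(180/\delta)\log m$, so the ratio (7) is at least $\delta h/360$.

Choosing a constant $h>360\alpha/\delta$ makes the reduction polynomial and proves (a).

For (b), let $h:=\lceil(\log m)^{1/\varepsilon}\rceil$. Then the reduction and the approximation algorithm run in quasi-polynomial time. Moreover, $\log n\le4h\log m\le4h^{1+\varepsilon}$. For large $m$, it follows that

$$
(\log n)^{1-\varepsilon}\le4h^{1-\varepsilon^2}<\frac{\delta h}{360}.
$$

For (c) and (d), we use the random schedule. Here $2^r-1\le n\le2^{13r/\delta}$, so $\log n=\Theta(r)$. The reduction and the approximation algorithm together take time $2^{Cr}m^{O(1)}$, where the constant $C$ depends only on $\delta$ and on the algorithm. By Lemma 6, with probability at least $7/8$, the ratio (7) is at least

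$$
\frac{r}{15\ln\lceil m/r\rceil+30}.
\tag{8}
$$

For (c), suppose that the original formula has $\nu$ clauses, and let $r:=\lfloor\nu/\log\nu\rfloor$. The total running time is $2^{o(\nu)}$. Since $m/r\le(\log\nu)^{O(1)}$, the ratio (8) is

$$
\Omega\Bigl(\frac{r}{\log\log r}\Bigr)=\Omega\Bigl(\frac{\log n}{\log\log\log n}\Bigr).
$$

An approximation with an asymptotically smaller factor would thus contradict ETH.

For (d), take $\beta$ and $\delta$ from Gap-ETH, and let $r:=\lfloor\beta m/(2C)\rfloor$. The total running time is $O(2^{\beta m})$. Now $m/r$ is bounded by a constant, so the ratio (8) is $\Omega(r)=\Omega(\log n)$. An $o(\log n)$-approximation would thus contradict Gap-ETH. $\square$

Together with the algorithm of Roch et al. [21], part (d) shows that, under Gap-ETH, the best polynomial-time approximation factor for Problem (1) is of order $\log n$.

The lower bounds carry over to the pricing problem in which the follower buys a minimum-cost perfect matching. There, too, a uniform toll gives an $O(\log n)$-approximation [7].

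**Corollary 8.** *All statements of Theorem 7 hold for Stackelberg pricing with one follower who buys a minimum-cost perfect matching in a bipartite graph with $n$ tollable edges.*

*Proof.* We apply the standard node splitting [13] to the network of Section 3.1. Create a left node $v^+$ for each $v\ne t$ and a right node $v^-$ for each $v\ne s$. Each arc $(v,w)$ becomes an edge $v^+w^-$ with the same cost, which is tollable exactly if the arc is. For each $v\notin\{s,t\}$, add a fixed edge $v^+v^-$ of cost zero.

The arcs selected by a perfect matching form an $s$–$t$ path together with node-disjoint directed cycles. Since the network is acyclic, they form just the path. Conversely, every $s$–$t$ path extends to a unique perfect matching by edges of the form $v^+v^-$. This bijection preserves cost and revenue for all tolls. $\square$
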